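\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\br}{\mathbf r}
\newcommand{\eps}{\varepsilon}

\title[Reflected KPZ fixed points]{Edge fluctuations for growing extreme characters of $U(\infty)$: reflected KPZ fixed points and the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the space-time scaling limit, at the edge of a facet and for general initial data, of the $(2+1)$-dimensional growth process that realizes growing extreme characters of $U(\infty)$. The limit is an infinite system of KPZ fixed points, driven by independent directed landscapes, each reflected off the preceding one. It is given by an explicit max--min formula. When started from a point, it has the Airy line ensemble as its law at a fixed time. This yields a construction of the Airy line ensemble from independent landscapes, a Markov dynamics for which that ensemble is attracting, and its universality for a class of growth models that need have neither a determinantal structure nor a Gibbs property.
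\end{abstract}

\maketitle

\section{Introduction}

Once a random growth process is known to have a limit shape, one wants to describe the fluctuations around it as a field in space and time, for every initial condition. In one space dimension this has been achieved for the basic models. Matetski--Quastel--Remenik \cite{MQR} showed that TASEP converges, from general initial data, to a Markov process called the \emph{KPZ fixed point}. Dauvergne--Ortmann--Vir\'ag \cite{DOV} constructed the random directed metric that drives it, the \emph{directed landscape}. This paper gives such a description at the edge of a facet of a surface growing in two space dimensions.

The surface comes from representation theory. An extreme character of $U(\infty)$ defines a random Gelfand--Tsetlin pattern, that is, a random stepped surface. Borodin--Bufetov--Olshanski \cite{BBO} proved that a limit shape forms when the parameters of the character grow with the rank. Their motivation \cite[Section 3.3]{BBO} was the Markov dynamics of Borodin--Ferrari \cite{BF}, whose continuous-time version increases the parameter $\gamma^+$ of the character at unit speed. For this dynamics the hydrodynamic limit from general initial data was established by Lerouvillois--Toninelli \cite{LT}, and stationary states were found by Toninelli \cite{Ton}.

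The limit shape consists of flat facets and a curved part. In the curved part the fluctuations at a fixed time are Gaussian \cite{BF,BG}. At the boundary of a facet one sees instead a sequence of level lines of the surface. For the Plancherel characters, Borodin--Kuan \cite{BK} showed that at a fixed time these lines are governed by the extended Airy kernel, and thus by the \emph{Airy line ensemble} of Pr\"ahofer--Spohn \cite{PS} and Corwin--Hammond \cite{CH}.

The first line evolves as TASEP, so its full scaling limit is known. For the other lines, the results known to us rest on determinantal formulas. These require special initial data and hold only along space-like paths, see \cite[Theorem 1.1]{BF}. They do not give the joint law of the second line at two times along a characteristic, even for the simplest initial condition.

In terms of level lines the dynamics is easy to state. There are ordered paths $H_1\ge H_2\ge\cdots$ on $\Z$ with steps $\pm1$. Each local maximum of each path moves down by $2$ at rate one, and it pushes down the later paths that touch it at that point.

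Let us describe the limit. Take independent directed landscapes $\cL_1,\cL_2,\dots$. For a continuous path $\pi$, let $W_k(\pi;s,t)$ be its length in $\cL_k$ between times $s$ and $t$. Given initial profiles $f_1\ge f_2\ge\cdots$, define recursively
\begin{equation}\label{formula}
h_k(x,t)=\sup_{\substack{\pi:[0,t]\to\R\\ \pi(t)=x}}\min\Big\{f_k(\pi(0))+W_k(\pi;0,t),\ \inf_{0<s\le t}\big[h_{k-1}(\pi(s),s)+W_k(\pi;s,t)\big]\Big\}.
\end{equation}
For $k=1$ the second term is omitted, and $h_1$ is the KPZ fixed point.

\begin{theorem}\label{intro1}
Rescale time by $N$, space by $N^{2/3}$ and heights by $N^{1/3}$ around any characteristic of the first line. If the initial lines converge to $f_1,f_2,\dots$, then the lines converge jointly in distribution to $h_1,h_2,\dots$, locally uniformly in space and positive time. The limit does not change if pushing is supplemented by an arbitrary repulsion of range $o(N^{1/3})$.
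\end{theorem}

The precise statement is Theorem \ref{main}. The limit is a Markov process in which $h_k$ evolves as a KPZ fixed point as long as it is strictly below $h_{k-1}$, see Proposition \ref{properties}. Our second result identifies its most symmetric state.

\begin{theorem}\label{intro2}
If every $f_k$ equals $0$ at the origin and $-\infty$ elsewhere, then $(h_k(\cdot,1))_{k\ge1}$ is the parabolic Airy line ensemble. The same ensemble is the rescaled large-time limit for all initial data with $f_1(x)/\sqrt{|x|}\to-\infty$ as $|x|\to\infty$. The corresponding statement holds for all the lattice models of Theorem \ref{intro1}.
\end{theorem}

See Theorem \ref{airy}. In particular, the second Airy line has the representation
\begin{equation}\label{second}
\cP_2(x)=\sup_{\pi(0)=0,\ \pi(1)=x}\ \inf_{0<s\le1}\big[\cL_1(0,0;\pi(s),s)+W_2(\pi;s,1)\big],
\end{equation}
jointly with $\cP_1(x)=\cL_1(0,0;x,1)$.

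Formula \eqref{formula} is Skorokhod's reflection formula applied along each path. The closest earlier construction is that of Warren \cite{War}, who obtained the eigenvalues of GUE minors from independent Brownian motions, each reflected off the previous level. Warren--Windridge \cite{WW} gave lattice recursions of the kind used below. Here the objects being reflected are whole KPZ fixed points. The Airy line ensemble also arises from disjoint paths in a \emph{single} landscape, see Dauvergne--Zhang \cite{DZ}; that is the limit of the Robinson--Schensted--Knuth dynamics rather than of the dynamics studied here. Borodin--Bufetov--Ferrari \cite{BBF} studied TASEP with a wall that \emph{blocks} it. Blocking preserves the max-plus linearity of TASEP, while pushing does not, and this is the source of the minimum in \eqref{formula}.

The proof does not use the integrability of the two-dimensional model. We write the dynamics as an obstacle problem for last passage percolation and prove that its solution is stable under convergence of the environment. The input is the convergence of last passage percolation to the directed landscape, due to Dauvergne--Vir\'ag \cite{DV}, together with one-point tail bounds. The Airy line ensemble is then identified in one special model, by the theorem of Dimitrov et al.\ \cite{DFF}, and universality carries it to all the others.

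\section{Preliminaries}

\subsection{Stacks and Gelfand--Tsetlin patterns}

A \emph{layer} is a function $H:\Z\to\Z$ with $H(z)\equiv z\pmod 2$ and $|H(z+1)-H(z)|=1$. A \emph{stack} is a sequence of layers $H_1\ge H_2\ge\cdots$.

A \emph{box} is a point $p=(i,j)\in\Z^2$; it lies in the column $i-j$. Boxes are ordered coordinatewise, and $p<q$ means $p\le q$, $p\ne q$. A box is \emph{present} in $H$ if $H(i-j)\ge-(i+j)$. The present boxes form an up-set, which determines $H$. Its minimal elements, the \emph{corners}, correspond to the local maxima of $H$.

In the \emph{growth process}, each corner of each layer is removed at rate one. A box removed from layer $k$ is removed at the same moment from all later layers in which it is present; it is necessarily a corner of those layers. For each $K$ the first $K$ layers form a Markov process with bounded local rates, so the process is well defined. We write $H_k(\theta,z)$ for the stack at time $\theta$.

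An infinite Gelfand--Tsetlin pattern $\lambda^{(1)}\prec\lambda^{(2)}\prec\cdots$ gives a stack by the rule
\[
(i,j)\text{ is present in layer }k\iff j\ge0\ \text{ and }\ i\ge\lambda^{(k+j)}_{j+1}.
\]
Thus layer $k$ records the $k$th smallest coordinate of all the signatures. Under this map the growth process is the dynamics of \cite[Section 1.1]{BF}. If the initial pattern is sampled from an extreme character, then the pattern at time $\theta$ is sampled from the character with $\gamma^+$ increased by $\theta$.

\subsection{Removal times}

Let $D_k$ be the set of boxes initially present in layer $k$, so that $D_1\supset D_2\supset\cdots$. Let $T_k(q)$ be the time at which $q$ is removed from layer $k$. Put $T_k=0$ outside $D_k$, and $T_0=+\infty$.

Give each box of each layer a clock which starts when the box becomes a corner and rings after time $\xi_k(q)$. The $\xi_k(q)$ are independent standard exponential variables. The clock of $q$ rings at time
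\[
S_k(q)=\xi_k(q)+\max\{T_k(q-e_1),T_k(q-e_2)\},
\]
and the growth process is described by $T_k(q)=\min\{S_k(q),T_{k-1}(q)\}$ for $q\in D_k$.

We allow more general interactions. Let $r\ge0$ be an integer and $\br=(r,r)$. A \emph{repulsive growth of range $r$} is any random family of nondecreasing functions $T_k:\Z^2\to[0,\infty]$, vanishing outside $D_k$, such that
\begin{equation}\label{rule}
\min\{S_k(q),T_{k-1}(q-\br)\}\ \le\ T_k(q)\ \le\ \min\{S_k(q),T_{k-1}(q)\},\qquad q\in D_k .
\end{equation}
At time $\theta>0$ a box is present in layer $k$ if $T_k(q)>\theta$. In words: the layers stay ordered, and a box may leave before its clock rings only if the previous layer is less than $2r$ above it or pushes it. Nothing else is assumed about the rule. The case $r=0$ is the growth process.

\subsection{The directed landscape}

We refer to \cite{DOV} for the following facts. The directed landscape is a random continuous function $\cL(p;q)$ of two points $p=(y,s)$, $q=(x,t)$ with $s<t$. It satisfies $\cL(p;q)\ge\cL(p;b)+\cL(b;q)$ for every point $b$ at an intermediate time. Its restrictions to disjoint time intervals are independent. Its law is invariant under translations and under $\cL\mapsto a^{-1}\cL(a^2y,a^3s;a^2x,a^3t)$, $a>0$. The operators
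\[
\Phi_{s,t}f(x)=\sup_y\,[f(y)+\cL(y,s;x,t)]
\]
give the KPZ fixed point \cite{NQR}.

For such a pair of points we use the notation
\begin{equation}\label{notation}
\Delta=x-y,\qquad \tau=t-s,\qquad \Lambda=1+\min(|x|,|y|),\qquad Q(p,q)=\Delta^2/\tau+\tau^{1/4},
\end{equation}
and we set $Q(p,p)=0$. By \cite[Corollary 10.7]{DOV}, almost surely on every bounded time interval
\begin{equation}\label{shape}
\cL(p;q)\le-\Delta^2/(2\tau)+C\tau^{1/4}\Lambda
\end{equation}
with a random constant $C$.

For a continuous path $\pi$ put $\bar\pi(s)=(\pi(s),s)$. Its \emph{length} is
\[
W(\pi;s,t)=\inf\sum_{i=1}^m\cL(\bar\pi(s_{i-1});\bar\pi(s_i))\in[-\infty,\infty),
\]
the infimum being over partitions $s=s_0<\dots<s_m=t$; also $W(\pi;t,t)=0$. Refining a partition can only decrease the sum, so length is additive. Any two points $p,q$ as above are joined by a \emph{geodesic}, a path of length $\cL(p;q)$.

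\begin{lemma}\label{modulus}
If $W(\pi;0,t)>-\infty$, then
\[
\eps(\delta):=\sup_{0<s'-s\le\delta}\big[\,|W(\pi;s,s')|+Q(\bar\pi(s),\bar\pi(s'))\,\big]\longrightarrow0\qquad\text{as }\delta\to0 .
\]
\end{lemma}

\begin{proof}
The function $s\mapsto W(\pi;0,s)$ is upper semicontinuous. For $s>0$ this follows by moving the last point of a partition, and for $s=0$ it follows from \eqref{shape}. In the same way $s\mapsto W(\pi;s,t)$ is upper semicontinuous. The sum of the two functions is a finite constant, so both are continuous. This handles the first term. For the second, combine $W(\pi;s,s')\le\cL(\bar\pi(s);\bar\pi(s'))$ with \eqref{shape}.
\end{proof}

\subsection{Last passage percolation}

Fix $\rho\in(0,1)$, the particle density of TASEP along the characteristic. Put $\kappa=\rho(1-\rho)$ and $\sigma=\kappa^{-1/3}N^{1/3}$. To a box $p=(i,j)$ assign
\[
\ell(p)=\frac{i}{1-\rho}+\frac j\rho,\qquad t(p)=\frac{\ell(p)}N,\qquad x(p)=\frac{i-j-(1-2\rho)\ell(p)}{2\kappa^{1/3}N^{2/3}} .
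\]
The linear form $x$ vanishes on the characteristic direction $v=((1-\rho)^2,\rho^2)$, and $\ell(v)=1$.

We identify a box with the point $(x(p),t(p))$ when we speak of convergence or compact sets, and when we use \eqref{notation}. Every point of $\R^2$ is a limit of boxes as $N\to\infty$. If $p_N$ and $q_N$ converge and the limit of $q_N$ is at a strictly later time, then $p_N<q_N$ for large $N$.

The weight of an up-right lattice path $\gamma$ from $p$ to $q$ is
\[
w_k(\gamma)=\sigma^{-1}\Big(\sum_{b\in\gamma,\ b\ne p}\xi_k(b)-\ell(q-p)\Big).
\]
It is additive under concatenation. Let $d_k(p,q)$ be the maximal weight of such a path, and call the maximizing paths geodesics.

\begin{theorem}[Dauvergne--Vir\'ag \cite{DV}]\label{DVthm}
As $N\to\infty$, $d_k$ converges in distribution to the directed landscape, uniformly on compact sets of pairs of points with $\tau>0$.
\end{theorem}

In \cite{DV} time is measured along a coordinate axis. On compact sets that time differs from ours by $O(N^{-1/3})$, which does not affect uniform convergence. Neither does the omission of the first box of a path.

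\begin{theorem}[Johansson \cite{Joh}, Ledoux--Rider \cite{LR}; see {\cite[Theorem 4.1]{BGZ}}]\label{LRthm}
Let $G(m,n)$ be the last passage time across an $m\times n$ rectangle of independent standard exponential weights. For every $\psi>1$ there are $C,c>0$ such that, if $\psi^{-1}\le m/n\le\psi$, then for all $y>0$
\[
\mathbb P\big(|G(m,n)-(\sqrt m+\sqrt n)^2|\ge y(m+n)^{1/3}\big)\le Ce^{-cy}.
\]
\end{theorem}

\subsection{The Airy line ensemble}

Let $\cP=(\cP_1>\cP_2>\cdots)$ be the parabolic Airy line ensemble \cite{CH}, normalized so that $\cP_1$ has the law of $\cL(0,0;\cdot,1)$.

A random stack has the \emph{Gibbs property} if the following holds for every $K$ and every finite interval. Given $H_K$, and given $H_1,\dots,H_{K-1}$ outside the interval, these $K-1$ layers are uniformly distributed over all their ordered completions.

\begin{theorem}[Dimitrov et al.\ {\cite[Corollary 1.3]{DFF}}]\label{DFFthm}
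Let $H^N$ be random stacks with the Gibbs property, let $c_N\in\Z$, and put $P_k^N(x)=N^{-1/3}(H_k^N(\lfloor2N^{2/3}x\rfloor)+c_N)$. If $P_1^N\to\cP_1$ in finite-dimensional distributions, then $(P_k^N)_{k\ge1}\to\cP$ in distribution, locally uniformly.
\end{theorem}

\section{Main result and discussion}

\subsection{The main result}

Call $f=(f_k)_{k\ge1}$ \emph{admissible} if the functions $f_k:\R\to[-\infty,\infty)$ are upper semicontinuous, none is identically $-\infty$, $f_1\ge f_2\ge\cdots$, and $f_1(x)\le A(1+|x|)$ for some $A$.

As in \cite{MQR}, we use convergence of hypographs. We write $f^N\to f$ if $f_1^N(x)\le A(1+|x|)$ with $A$ independent of $N$, and for all $k$ and $x$:
\begin{itemize}
\item $\limsup f_k^N(x_N)\le f_k(x)$ for every sequence $x_N\to x$;
\item $f_k^N(x_N)\to f_k(x)$ for some sequence $x_N\to x$.
\end{itemize}
For a fixed $A$ this convergence is metrizable.

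The rescaled layers are
\begin{equation}\label{scaling}
h_k^N(x,t)=\frac{H_k(Nt,z)+(1-2\rho)z+2\kappa Nt}{2\kappa^{2/3}N^{1/3}},\qquad z=\big\lfloor(1-2\rho)Nt+2\kappa^{1/3}N^{2/3}x\big\rfloor .
\end{equation}

\begin{theorem}\label{main}
For each $N$ consider a repulsive growth of range $r_N=o(N^{1/3})$ with a deterministic initial stack. Assume that $f^N:=h^N(\cdot,0)\to f$, where $f$ is admissible. Then the functions $h_k$ defined by \eqref{formula} are almost surely finite and continuous on $\R\times(0,\infty)$, and
\[
(h_k^N)_{k\ge1}\longrightarrow(h_k)_{k\ge1}
\]
in distribution, for uniform convergence of each coordinate on compact subsets of $\R\times(0,\infty)$.
\end{theorem}

The proof is given in Section \ref{proof}. By conditioning, the theorem extends to random initial stacks that are independent of the clocks and converge in distribution, with $A$ tight. The supremum in \eqref{formula} is measurable because it is taken over a Polish space of paths.

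Every admissible $f$ occurs as a limit. To see this, take $\rho=1/2$ and replace $N$ by $2N$, so that \eqref{scaling} becomes
\begin{equation}\label{half}
N^{-1/3}\big(H_k(2Nt,\lfloor2N^{2/3}x\rfloor)+Nt\big).
\end{equation}
Let $H_k(0,z)$ be the largest integer of the parity of $z$ not exceeding $\sup_y[N^{1/3}f_k(y)-|z-2N^{2/3}y|]$. For large $N$ this is a stack. Its rescaled layers are $\sup_y[f_k(y)-2N^{1/3}|x-y|]+O(N^{-1/3})$. They converge to $f$, with $A+1$ in place of $A$.

\subsection{The limit as a Markov process}

Let $\Phi^k_{s,t}$ denote the operators associated with $\cL_k$.

\begin{proposition}\label{properties}
Let $f$ be admissible.
\begin{itemize}
\item[(i)] For $s>0$ the state $h(\cdot,s)$ is admissible, and the later states are given by \eqref{formula} started at time $s$ from $h(\cdot,s)$. Thus $h$ is a time-homogeneous Markov process.
\item[(ii)] We have $h_k\le h_{k-1}$, and $h_k(\cdot,t)\le\Phi^k_{s,t}h_k(\cdot,s)$ for $0<s<t$. If $h_k(x,t)<h_{k-1}(x,t)$, then the second inequality is an equality at $x$ for all $s$ close enough to $t$.
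\item[(iii)] The process $a^{-1}h(a^2x,a^3t)$ has the law of the process started from $a^{-1}f(a^2x)$.
\item[(iv)] If admissible data $f^{(n)}$ converge to $f$, then the corresponding processes converge in the sense of Theorem \ref{main}.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Taking $s=t$ in \eqref{formula} gives $h_k\le h_{k-1}$. By \eqref{shape}, $h_1(x,s)\le C(1+|x|)$ for bounded $s$. So the state is admissible.

Let $V_k(\pi)$ denote the minimum in \eqref{formula}. Additivity of length gives
\[
V_k(\pi)=\min\Big\{V_k(\pi|_{[0,s]})+W_k(\pi;s,t),\ \inf_{s<s'\le t}\big[h_{k-1}(\bar\pi(s'))+W_k(\pi;s',t)\big]\Big\}.
\]
The supremum over the initial part of $\pi$, with $\pi(s)$ fixed, replaces $V_k(\pi|_{[0,s]})$ by $h_k(\bar\pi(s))$. Induction on $k$ gives the claim.

(ii) The second inequality follows from (i). Suppose that $h_k(x,t)<h_{k-1}(x,t)$, and let $s\uparrow t$. Let $y$ attain the supremum in $\Phi^k_{s,t}h_k(\cdot,s)(x)$. Then $\cL_k(y,s;x,t)\ge h_k(x,t)-h_k(y,s)$. By \eqref{shape} and the linear bound, $y\to x$. Continuity of $h_k$ then gives $\cL_k(y,s;x,t)\ge-o(1)$.

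Split a geodesic from $(y,s)$ to $(x,t)$ at any of its points. By \eqref{shape} both parts have length at most $o(1)$. Hence both have length $o(1)$, and the splitting point tends to $(x,t)$, uniformly. For this geodesic, the obstacle term of the formula in (i) is $h_{k-1}(x,t)-o(1)>h_k(x,t)$. The minimum of the two terms is at most $h_k(x,t)$. So the other term, which equals $\Phi^k_{s,t}h_k(\cdot,s)(x)$, is at most $h_k(x,t)$.

(iii) This is the scale invariance of the landscapes.

(iv) For each $n$ choose $N(n)$ so large that the stack constructed above from $f^{(n)}$ has rescaled data within $1/n$ of $f^{(n)}$, and its rescaled growth process is within $1/n$ in law of the process started from $f^{(n)}$. Apply Theorem \ref{main} along the sequence $N(n)$.
\end{proof}

\subsection{The Airy line ensemble as an attractor}

The \emph{narrow wedge} is the admissible $f$ with $f_k(0)=0$ and $f_k(x)=-\infty$ for $x\ne0$, for all $k$.

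\begin{theorem}\label{airy}
\begin{itemize}
\item[(i)] For the narrow wedge, $(h_k(\cdot,1))_{k\ge1}$ has the law of $\cP$.
\item[(ii)] If $f$ is admissible and $f_1(x)/\sqrt{|x|}\to-\infty$ as $|x|\to\infty$, then $(t^{-1/3}h_k(t^{2/3}\cdot,t))_{k\ge1}\to\cP$ in distribution as $t\to\infty$.
\item[(iii)] Fix any initial stack with $(H_1(0,z)+(1-2\rho)z)/\sqrt{|z|}\to-\infty$ as $|z|\to\infty$. For every repulsive growth of range $o(N^{1/3})$, we have $(h_k^N(\cdot,1))_{k\ge1}\to\cP$ in distribution.
\end{itemize}
\end{theorem}

We need one exact property of the growth process. It is contained in \cite{BF}; here is a direct proof.

\begin{lemma}\label{gibbs}
Start the growth process from $H_k(0,z)=-|z|$ for all $k$. At every time the stack has the Gibbs property.
\end{lemma}

\begin{proof}
The boxes removed from the first $K$ layers form Young diagrams $\mu^1\subset\dots\subset\mu^K$. It suffices to show that the probability of such a chain depends only on $\mu^K$. Indeed, changing the layers on a finite interval keeps them below $-|z|$.

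Let $n(\mu)$ be the number of boxes that can be deleted from $\mu$. Then $n(\mu)+1$ boxes can be added, so the total rate of leaving the chain is $\sum_{k\le K}(n(\mu^k)+1)$.

A transition into the chain adds one box $b$ to consecutive diagrams $\mu^k,\dots,\mu^m$, where $\mu^k$ is the first diagram containing $b$. Such transitions are in bijection with the pairs $(m,b)$ in which $b$ can be deleted from $\mu^m$. Each has rate one, and it changes $\mu^K$ only if $m=K$.

Hence a function $g_\theta(\mu^K)$ solves the forward equation provided that
\[
\frac{d}{d\theta}g_\theta(\mu)=\sum_{b}g_\theta(\mu\setminus b)-(K+n(\mu))\,g_\theta(\mu),
\]
where $b$ runs over the boxes that can be deleted from $\mu$. Take the solution with $g_0=\mathbf 1_{\mu=\varnothing}$. The forward equation is triangular with respect to the total number of boxes, so its solution is unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{airy}]
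Under the scaling \eqref{half}, the initial stack of Lemma \ref{gibbs} converges to the narrow wedge. By Theorem \ref{main}, the rescaled stack at $t=1$ converges to $h(\cdot,1)$, whose first line is $\cL_1(0,0;\cdot,1)$. By Lemma \ref{gibbs} and Theorem \ref{DFFthm}, it also converges to $\cP$. This proves (i).

In (ii), the data $t^{-1/3}f(t^{2/3}\cdot)$ converge to the narrow wedge. Indeed, the hypothesis on $f_1$ gives the upper bound for all layers, and each $f_k$ is finite at some point. Apply Proposition \ref{properties}(iii) and (iv).

In (iii), the rescaled initial stacks converge to the narrow wedge for the same reason. Apply Theorem \ref{main}.
\end{proof}

For the narrow wedge, it follows that
\[
\big(e^{-s/3}h_k(e^{2s/3}x,e^s)\big)_{k\ge1,\ x\in\R},\qquad s\in\R,
\]
is a stationary Markov process with marginal law $\cP$. Part (ii) applies to the random state $h(\cdot,1)$, by \eqref{shape}. Therefore the rescaled states at times $1$ and $t$ become independent as $t\to\infty$. So the edge forgets its past along a characteristic, in contrast with the behavior conjectured for the curved part in \cite[Conjecture 1.4]{BF}.

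We have treated the flow of $\gamma^+$, and the facet whose first line is TASEP. The other facet and the discrete-time flows of \cite[Section 3.3]{BBO} are not treated here. We also have no formula for the distribution of $h_k$, $k\ge2$, for general initial data.

\section{Proof of Theorem \ref{main}}\label{proof}

There are two difficulties. A layer meets its obstacle at all time scales, so we need control of last passage times between arbitrarily close points. Also, the initial data may be singular, and then the obstacle is not equicontinuous near time zero. Proposition \ref{uniform} deals with the first difficulty and Proposition \ref{wedge} with the second. After Proposition \ref{uniform}, the argument is deterministic.

\subsection{Plan of the proof}

Define
\[
U_k(q)=\frac{T_k(q)-\ell(q)}\sigma,\qquad \varphi(q)=-\frac{\ell(q)}\sigma=-\kappa^{1/3}N^{2/3}t(q),\qquad \eta_N=\frac{\ell(\br)}\sigma\to0 .
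\]
Then $U_k\ge\varphi$, with equality outside $D_k$. A shift by $\br$ changes $x$ and $t$ by $o(1)$.

We first restate the assumption on the initial data. For a box $p=(i,j)$ in the column $z=i-j$,
\begin{equation}\label{ellid}
2\kappa\,\ell(p)=i+j-(1-2\rho)z,\qquad 2\kappa\sigma=2\kappa^{2/3}N^{1/3}.
\end{equation}
So for $p\in D_k$ we have $\varphi(p)\le f_k^N(\tilde x)$, with equality for the first present box of the column. Here
\[
\tilde x=\frac{z}{2\kappa^{1/3}N^{2/3}}=x(p)+O(N^{-1/3}|\varphi(p)|).
\]
For large $N$ this gives the following three statements. In the first two, the boxes may lie in $D_k$ or be adjacent to it.
\begin{itemize}
\item[(I1)] $\varphi(p)\le A'(1+|x(p)|)$, with $A'$ independent of $N$.
\item[(I2)] If $x(p_N)\to y$ and $\varphi(p_N)$ is bounded below, then $t(p_N)\to0$ and $\limsup\varphi(p_N)\le f_k(y)$.
\item[(I3)] If $f_k(y)>-\infty$, there are $p_N\in D_k$ with $p_N\to(y,0)$ and $\varphi(p_N)\to f_k(y)$.
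\end{itemize}

For $p\le q$ we have $|\Delta|\le CN^{1/3}\tau$. Together with (I1), this shows that only finitely many boxes of $D_k$ lie below a given $q$. It also shows that their times are at least $-CN^{-1/3}$ if $q$ stays in a compact set.

Next we iterate \eqref{rule}. Write $\gamma_{b}$ for the part of a path $\gamma$ from $b$ to its end.

Starting from $q\in D_k$, repeatedly step to the predecessor with the larger value of $T_k$, until a box $p\notin D_k$ is reached. By the upper bound in \eqref{rule}, the resulting path $\gamma$ from $p$ to $q$ satisfies
\begin{equation}\label{up}
U_k(q)\le\varphi(p)+w_k(\gamma),\qquad U_k(q)\le U_{k-1}(b)+w_k(\gamma_b)\quad\text{for all }b\in\gamma .
\end{equation}
By the lower bound in \eqref{rule} and induction along the path, \emph{every} path $\gamma$ from a box $p\in D_k$ to $q$ satisfies
\begin{equation}\label{low}
U_k(q)\ge\min\Big\{U_k(p)+w_k(\gamma),\ \min_{b\in\gamma}\big[U_{k-1}(b-\br)-\eta_N+w_k(\gamma_b)\big]\Big\}.
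\end{equation}
For $k=1$, the terms with $U_{k-1}$ are absent here and below.

\begin{proposition}\label{uniform}
There is $c>0$ with the following property. For every $k$ and $T$ there is a tight sequence of random variables $C_N$ such that, for all boxes $p<q$ with times in $[-T,T]$,
\begin{equation}\label{twosided}
-C_N\big(\Delta^2/\tau+\tau^{1/4}\Lambda\big)\le d_k(p,q)\le-c\,\Delta^2/\tau+C_N\tau^{1/4}\Lambda .
\end{equation}
\end{proposition}

Call a sequence of realizations of the weights \emph{regular} if, for every $k$, the following holds. The functions $d_k$ converge as in Theorem \ref{DVthm} to a realization $\cL_k$ of the directed landscape, and \eqref{twosided} holds for every $T$ with a constant independent of $N$.

In the next two propositions we fix a regular sequence, and any removal times satisfying \eqref{rule}.

\begin{proposition}\label{wedge}
For every $k$ and every compact set there is $C$ such that the following holds for large $N$. If $p\in D_k$ and $q\ge p^+:=p+(k-1)\br$, and $p,q$ lie in the compact set, then
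\[
U_k(q)\ge\varphi(p)-C\big(Q(p^+,q)+\eta_N\big).
\]
\end{proposition}

\begin{proposition}\label{converge}
For every $k$, the function $h_k$ is finite on $\R\times(0,\infty)$, and $U_k(q_N)\to h_k(x,t)$ whenever $q_N\to(x,t)$ with $t>0$.
\end{proposition}

Since this holds for all sequences $q_N$, it follows that $h_k$ is continuous and that the convergence is uniform on compact subsets of $\R\times(0,\infty)$.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{DVthm} and Proposition \ref{uniform}, every subsequence has a further subsequence along which the functions $d_k$ and the constants $C_N$, for all $k$ and all integer $T$, converge jointly in distribution. The limits $\cL_k$ are independent.

By Skorokhod's representation theorem we may assume almost sure convergence. We extend the probability space so that, for each $N$, it carries the weights and removal times with their original joint law. The sequence of weights is then almost surely regular, and Proposition \ref{converge} applies.

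It remains to pass from removal times to heights. Let $(x_N,t_N)\to(x,t)$ with $t>0$, and let $z_N$ be the corresponding column in \eqref{scaling}. Given $y\in\R$, choose a box $q_N$ in that column with
\[
y_N:=(Nt_N-\ell(q_N))/\sigma\to y .
\]
Then $q_N\to(x,t)$. By the definition of $U_k$, this box is present in layer $k$ at time $Nt_N$ if and only if $U_k(q_N)>y_N$. By \eqref{ellid}, it is present if and only if $h_k^N(x_N,t_N)\ge y_N$. Taking $y$ on either side of $h_k(x,t)$, we obtain $h_k^N(x_N,t_N)\to h_k(x,t)$. This is locally uniform convergence.
\end{proof}

\subsection{Proof of Proposition \ref{uniform}}

This is a chaining argument of the type used in \cite{BSS,BGZ}. We drop the index $k$. The symbol $\asymp$ denotes equality up to positive factors that do not depend on $N$ or on the boxes.

\emph{Step 1: one pair of boxes.} Let $q-p=(a_1,a_2)$. Since $\rho^2a_1-(1-\rho)^2a_2=2\kappa^{4/3}N^{2/3}\Delta$,
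\[
\ell(q-p)-(\sqrt{a_1}+\sqrt{a_2})^2=\frac{(\rho^2a_1-(1-\rho)^2a_2)^2}{\kappa(\rho\sqrt{a_1}+(1-\rho)\sqrt{a_2})^2}\asymp\sigma\frac{\Delta^2}\tau .
\]
Also $(a_1+a_2)^{1/3}\asymp\sigma\tau^{1/3}$. We claim that there are constants $c_0,C_0,c,C>0$ such that, for all $y>0$,
\begin{equation}\label{onepair}
-C_0\Delta^2/\tau-y\tau^{1/3}\le d(p,q)\le-c_0\Delta^2/\tau+y\tau^{1/3}
\end{equation}
with probability at least $1-Ce^{-cy}$.

Choose $\psi$ so large that $(1+\psi^{-1/2})^2\max(\rho,1-\rho)<1$ and the ratio of the coordinates of $v$ lies in $[2/\psi,\psi/2]$. Call the pair \emph{steep} if $\min(a_1,a_2)<\max(a_1,a_2)/\psi$.

For a pair that is not steep, \eqref{onepair} is Theorem \ref{LRthm}. Adding $1$ to the sides of the rectangle and omitting the first weight are harmless, because $1/\sigma\le C\tau^{1/3}$.

For a steep pair, $\ell(q-p)\asymp\sigma\Delta^2/\tau$. The weights are nonnegative, so we have the deterministic bound
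\begin{equation}\label{steep}
d(p,q)\ge-\ell(q-p)/\sigma\ge-C\Delta^2/\tau .
\end{equation}
For the upper bound, enlarge the short side of the rectangle to $\psi^{-1}$ times the long side and apply Theorem \ref{LRthm}. By the choice of $\psi$, the centering term for the enlarged rectangle is at most $(1-c)\ell(q-p)+O(1)$. This proves \eqref{onepair}.

\emph{Step 2: dyadic grids.} For $n\ge0$ put $\delta_n=2^n/N$. Let $\cG_n$ be the set of boxes obtained by rounding to $\Z^2$ the points of the real $(i,j)$-plane with $t\in\delta_n\Z$ and $x\in\delta_n^{2/3}\Z$. Put $R(p,q)=1+|x(p)|+|x(q)|$, and let $T'$ be a large constant depending on $T$.

For each $n$ with $\delta_n\le T'$, and each pair $p<q$ in $\cG_n\cup\cG_{n+1}$ with times in $[-T',T']$, apply \eqref{onepair} with $y=Y\delta_n^{-1/12}R(p,q)$. At most $Cj^2\delta_n^{-10/3}$ of these pairs have $R\le j+1$. So the probability that one of the inequalities fails is at most
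\[
C\sum_{n:\,\delta_n\le T'}\ \sum_{j\ge1}j^2\delta_n^{-10/3}\exp\big(-cYj\delta_n^{-1/12}\big).
\]
This tends to $0$ as $Y\to\infty$, uniformly in $N$. Hence all these inequalities hold with a tight random $Y\ge1$. For pairs with $\tau\asymp\delta_n$, the error term $y\tau^{1/3}$ is at most $CY\delta_n^{1/4}R$.

\emph{Step 3: all pairs.} Let $B$ be a large constant. For a box $p$, choose $p^{(n)}\in\cG_n$ whose coordinates $t$ and $x$ are within $O(\delta_n)$ and $O(\delta_n^{2/3})$ of those of $p+B2^nv$. Choose $p_{(n)}$ in the same way near $p-B2^nv$.

For $B$ large we have $p<p^{(0)}<p^{(1)}<\cdots$. The pair $(p^{(n)},p^{(n+1)})$ has $\tau\asymp\delta_n$ and $|\Delta|\le C\delta_n^{2/3}$. Also $d(p,p^{(0)})\ge-C/\sigma\ge-C\delta_0^{1/3}$. Concatenating paths and summing a geometric series, we get
\begin{equation}\label{chain}
d(p,p^{(n)})\ge-CY\delta_n^{1/4}(1+|x(p)|).
\end{equation}
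The same bound holds for $d(p_{(n)},p)$.

Now let $p<q$ be arbitrary, and choose $n$ with $\delta_n\asymp\tau$. Then
\[
d(p,q)\le d(p_{(n)},q^{(n)})-d(p_{(n)},p)-d(q,q^{(n)}).
\]
The pair $(p_{(n)},q^{(n)})$ has time difference $\asymp\tau$ and displacement $\Delta+O(\tau^{2/3})$. By Step 2 and \eqref{chain},
\[
d(p,q)\le-c\Delta^2/\tau+CY\tau^{1/4}R(p,q).
\]

For the lower bound, steep pairs are covered by \eqref{steep}. If $\ell(q-p)$ is bounded, then $d(p,q)\ge-C/\sigma\ge-C\tau^{1/3}$. In the remaining case, take $\delta_n$ comparable to a sufficiently small multiple of $\tau$. Then $p^{(n)}<q_{(n)}$, and these two boxes have time difference $\asymp\tau$. Therefore
\[
d(p,q)\ge d(p,p^{(n)})+d(p^{(n)},q_{(n)})+d(q_{(n)},q)\ge-C\Delta^2/\tau-CY\tau^{1/4}R(p,q).
\]

Finally, $R\le2\Lambda+|\Delta|$ and $CY\tau^{1/4}|\Delta|\le\frac c2\Delta^2/\tau+C'Y^2\tau^{3/2}$. This gives \eqref{twosided} with $C_N=C''Y^2$. \qed

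\subsection{Proof of Proposition \ref{wedge}}

We begin with an estimate on geodesics.

\begin{lemma}\label{geodesic}
Let $p<q$ lie in a fixed compact set, and let $b$ lie on a geodesic for $d_k$ from $p$ to $q$. Then
\[
Q(p,b)\le CQ(p,q),\qquad d_k(b,q)\ge-CQ(p,q),
\]
and $b$ lies in a larger compact set. The constant and the larger set do not depend on $N$.
\end{lemma}

\begin{proof}
Let $\Delta,\tau$ refer to the pair $(p,q)$ and $\Delta',\tau'$ to the pair $(p,b)$. We may assume $b\neq p,q$. By \eqref{twosided},
\begin{gather*}
d_k(p,b)+d_k(b,q)=d_k(p,q)\ge-CQ(p,q),\\
d_k(p,b)\le-c\Delta'^2/\tau'+C\tau^{1/4},\qquad d_k(b,q)\le C\tau^{1/4}.
\end{gather*}
Here we used that $\Lambda$ is bounded as soon as one point of the pair is in a compact set. Both inequalities of the lemma follow. Moreover, $\Delta'^2\le C\tau Q(p,q)=C(\Delta^2+\tau^{5/4})$ is bounded.
\end{proof}

We prove the proposition by induction on $k$, for all compact sets at once. Apply \eqref{low} to a geodesic $\gamma$ for $d_k$ from $p^+\in D_k$ to $q$. The first term there is at least
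\[
\varphi(p^+)+d_k(p^+,q)\ge\varphi(p)-(k-1)\eta_N-CQ(p^+,q).
\]
This settles the case $k=1$.

Let $k\ge2$ and $b\in\gamma$. We have $p\in D_{k-1}$ and $b-\br\ge p^+-\br=p+(k-2)\br$. By Lemma \ref{geodesic}, the box $b-\br$ lies in a fixed compact set. The induction hypothesis and the translation invariance of $Q$ give
\[
U_{k-1}(b-\br)\ge\varphi(p)-C\big(Q(p^+,b)+\eta_N\big).
\]
By Lemma \ref{geodesic} again, $Q(p^+,b)\le CQ(p^+,q)$ and $w_k(\gamma_b)\ge-CQ(p^+,q)$. So every term in \eqref{low} satisfies the required bound. \qed

\subsection{Proof of Proposition \ref{converge}}

We use induction on $k$. As before, $V_k(\pi)$ denotes the minimum in \eqref{formula}. Note that $h_k\le h_1<\infty$ by \eqref{shape}.

Suppose that $f_k(y)>-\infty$ and $b_N\to b$, where $b$ is at a positive time. By (I3) and Proposition \ref{wedge}, we have $b_N\in D_k$ for large $N$, and
\begin{equation}\label{start}
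\liminf U_k(b_N)\ge f_k(y)-C\,Q\big((y,0),b\big).
\end{equation}
The constant depends only on a compact set containing $(y,0)$ and $b$.

Now fix $q_N\to(x,t)$ with $t>0$.

\emph{Step 1: the upper bound.} Pass to a subsequence along which $U_k(q_N)$ tends to its upper limit. Let $\gamma^N$ be the path from \eqref{up}, and let $p_N$ be its first box. Since $f_k\not\equiv-\infty$, \eqref{start} gives $U_k(q_N)\ge-C$. Hence, for all $b\le b'$ on $\gamma^N$,
\begin{equation}\label{confine}
-C\le\varphi(p_N)+d_k(p_N,b)+d_k(b,b')+d_k(b',q_N).
\end{equation}
All these boxes have times in $[-1,t+1]$ for large $N$, so \eqref{twosided} applies.

Take $b=b'=q_N$. The quadratic term in \eqref{twosided} dominates the linear bound (I1), so $x(p_N)$ is bounded. Then $\varphi(p_N)$ is bounded on both sides, and $t(p_N)\to0$.

Next take $b=b'$. We get $d_k(b,q_N)\ge-C$, so the whole path stays in a compact set.

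For general $b<b'$ we now get $d_k(b,b')\ge-C$, and therefore $|x(b')-x(b)|^2\le C(t(b')-t(b))$. By the Arzel\`a--Ascoli theorem, a subsequence of the paths converges uniformly to a continuous path $\pi:[0,t]\to\R$ with $\pi(t)=x$.

Let $0\le s=s_0<\dots<s_m=t$. Choose boxes $b_i^N\in\gamma^N$ converging to $\bar\pi(s_i)$, with $b_m^N=q_N$, and with $b_0^N=p_N$ if $s=0$. The weight of $\gamma^N$ from $b_0^N$ to $q_N$ is at most $\sum_id_k(b^N_{i-1},b^N_i)$. This sum converges to $\sum_i\cL_k(\bar\pi(s_{i-1});\bar\pi(s_i))$. Taking the infimum over partitions with $b_0^N$ fixed, we see that the upper limit of that weight is at most $W_k(\pi;s,t)$.

Insert this in \eqref{up}. For $s=0$ use (I2), and for $0<s\le t$ use the induction hypothesis. We obtain
\[
\limsup U_k(q_N)\le V_k(\pi)\le h_k(x,t).
\]
In particular, $h_k(x,t)>-\infty$.

\emph{Step 2: the lower bound.} Let $\pi$ be any continuous path with $\pi(t)=x$ and $V_k(\pi)>-\infty$. Then $f_k(\pi(0))$ and $W_k(\pi;0,t)$ are finite, so Lemma \ref{modulus} provides a modulus $\eps(\cdot)$.

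Fix $a\in(0,t)$, and a partition $a=s_0<\dots<s_m=t$ of mesh at most $\delta$. Choose boxes $b_i^N\to\bar\pi(s_i)$ with $b_m^N=q_N$. Let $\gamma^N$ be the concatenation of geodesics for $d_k$ between consecutive boxes $b_i^N$. We apply \eqref{low} to this path. The constants $C$ below may depend on $\pi$, but not on $a$ or $\delta$.

For each $i$, the weight of $\gamma^N$ from $b_i^N$ to $q_N$ converges to
\begin{equation}\label{tail}
\sum_{j>i}\cL_k(\bar\pi(s_{j-1});\bar\pi(s_j))\ge W_k(\pi;s_i,t).
\end{equation}
By \eqref{start} with $y=\pi(0)$, and \eqref{tail} with $i=0$, the first term in \eqref{low} has lower limit at least
\[
f_k(\pi(0))-C\eps(a)+W_k(\pi;a,t)\ge V_k(\pi)-C'\eps(a).
\]

For the other terms, let $b\in\gamma^N$ lie between $b^N_{i-1}$ and $b_i^N$. By Lemma \ref{geodesic}, uniformly in $b$,
\[
Q(b^N_{i-1},b)\le C\eps(\delta)+o(1),\qquad d_k(b,b_i^N)\ge-C\eps(\delta)-o(1).
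\]
So the distance from $b-\br$ to $\bar\pi(s_i)$ is at most $o(1)$ plus a quantity that tends to zero with $\delta$.

For large $N$, all these points lie in a compact subset of $\R\times[a/2,\infty)$ that does not depend on $\delta$. By the induction hypothesis, on this set $U_{k-1}$ converges uniformly to the uniformly continuous function $h_{k-1}$. Using \eqref{tail}, we get
\[
U_{k-1}(b-\br)-\eta_N+w_k(\gamma^N_b)\ge h_{k-1}(\bar\pi(s_i))+W_k(\pi;s_i,t)-\eps_a(\delta)-o(1),
\]
where $\eps_a(\delta)\to0$ as $\delta\to0$ for fixed $a$. The first two terms on the right add up to at least $V_k(\pi)$. Therefore
\[
\liminf U_k(q_N)\ge V_k(\pi)-C'\eps(a)-\eps_a(\delta).
\]
Let $\delta\to0$, then $a\to0$, and take the supremum over $\pi$. This gives $\liminf U_k(q_N)\ge h_k(x,t)$ and completes the proof. \qed

\appendix
\section*{Appendix: Examples}

(a) \emph{The one-sided Plancherel character.} The zero Gelfand--Tsetlin pattern gives the stack $H_k(0,z)=-|z|$. At time $N$ the pattern is sampled from the character with $\gamma^+=N$. The characteristic with parameter $\rho$ is then at the level $m\approx\rho^2N$, so $\gamma:=\gamma^+/m=\rho^{-2}$. It follows the endpoint $\gamma-2\sqrt\gamma$ of the limit shape in \cite[Appendix, Example (a)]{BBO}. As $\rho$ varies, all $\gamma>1$ are covered. Theorem \ref{main} gives the joint limit of the smallest coordinates of the signatures at any finite collection of times.

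Here $f$ is the narrow wedge, and \eqref{formula} reduces to \eqref{second} for $k=2$. Indeed, the first term of the minimum can be dropped, because
\[
\limsup_{s\to0}\big[\cL_1(0,0;\pi(s),s)+W_2(\pi;s,1)\big]\le W_2(\pi;0,1)
\]
by \eqref{shape} and the upper semicontinuity in the proof of Lemma \ref{modulus}.

(b) \emph{The flat stack.} Let all layers start from the zigzag with values $0$ and $-1$, and take $\rho=1/2$. Then $f_k\equiv0$. The limit at time $1$ is a line ensemble that is stationary in $x$. Its first line is a rescaled Airy$_1$ process \cite{MQR}. We do not know the distribution of its second line.

(c) \emph{A nonintegrable interaction.} Fix $r\ge1$. Keep the pushing rule, but let a corner of layer $k\ge2$ in the column $z$ be removed at rate $1+g$. Here $g\ge0$ is any bounded function of the first $k$ layers near $z$ that vanishes when $H_{k-1}(z)-H_k(z)\ge2r$. This is a repulsive growth of range $r$. In general it does not have the Gibbs property. By Theorem \ref{airy}(iii), its level lines, started from any stack with $H_1(0,z)\le C-c|z|$, converge to the Airy line ensemble under the scaling \eqref{half}.

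\end{document}
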